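\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Vol}{Vol}

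\begin{document}

\title[K-polystability and non-reductive groups]{K-polystable manifolds with non-reductive automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the test configurations with vanishing Donaldson--Futaki invariant for a class of K-semistable toric bundles over a curve. As a result, in every dimension $n\ge4$ we obtain a K-polystable polarized manifold whose connected automorphism group is the affine group of $\C^{n-3}$. Thus K-polystability does not imply reductivity. The same class contains a K-semistable fourfold with uncountably many smooth K-polystable degenerations, and a family of K-stable fivefolds with two different smooth K-stable limits. In particular, the K-moduli conjecture fails for general polarizations.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the automorphisms and the moduli of K-polystable polarized manifolds $(X,L)$. The notion of K-polystability, due to Tian and Donaldson \cite{Ti,Do}, was designed as an algebraic counterpart of the existence of a constant scalar curvature K\"ahler (CSCK) metric in $c_1(L)$. If such a metric exists, then $\Aut(X,L)$ is reductive, by the theorem of Matsushima and Lichnerowicz \cite{Ma,Lic}. Moreover, polarized CSCK manifolds have a Hausdorff moduli space \cite{FS,DN}. Both properties have been expected to follow from K-polystability alone.

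\begin{conj}[see \cite{CD,ACC}]\label{c:reductive}
The automorphism group of a K-polystable polarized manifold is reductive.
\end{conj}

\begin{conj}[Odaka \cite{Od}; see {\cite[Conj.~1.1]{Hat}}]\label{c:moduli}
K-polystable polarized varieties are parametrized by a separated moduli scheme. In particular, if two families of such varieties over a smooth curve are isomorphic away from a point, then their fibres at that point are isomorphic.
\end{conj}

Both statements are theorems for anticanonically polarized Fano varieties. Reductivity is proved in \cite{ABHX}, separatedness in \cite{BX}, and the uniqueness of the K-polystable degeneration of a K-semistable Fano variety in \cite{LWX}. For general polarizations, Codogni and Dervan \cite{CD} proposed a way to destabilize a variety with non-reductive automorphism group, and carried it out in many examples. Recently, Abban, Cascini and Cheltsov \cite{ACC} proved Conjecture~\ref{c:reductive} for smooth Fano threefolds with an arbitrary polarization.

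The existence of CSCK metrics is now known to be equivalent to uniform versions of K-polystability \cite{BJ,DZ,Tr}. On the other hand, Liu \cite{Liu} has presented a K-polystable fivefold with no CSCK metric, following the scheme of \cite{ACGT}; see also \cite{TZ}. Its connected automorphism group is $\C^\times$, and the obstruction is a degeneration whose polarization is irrational. That example removes the analytic reason for believing the two conjectures, but does not decide them. Our purpose is to show that both are false.

One step of our proof parallels the method used by Apostolov, Auvray and Sektnan \cite{AAS} to study cusp metrics. They consider Donaldson's functional on a polytope in which some facets have measure zero. They treat the measures as weights on which the functional depends linearly, and they test stability against explicit solutions by integration by parts. We argue similarly on an Okounkov body of a non-toric manifold. For a toric bundle over an elliptic curve, this body has two facets of measure zero. Over a curve of higher genus, the genus provides one more linear weight, with which we make the Futaki invariant vanish.

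After fixing conventions in Section~\ref{s:K}, we introduce our manifolds in Section~\ref{s:bundles}. They are projectivizations of extensions of vector bundles, indexed by an extension class $e$. The polarization is ample when $e$ vanishes nowhere. For the split extension it is nef and big, but it restricts to a non-torsion line bundle of degree zero on a curve, as in Zariski's example \cite{Za}.

In Section~\ref{s:criterion} we bound the Donaldson--Futaki invariant of an arbitrary test configuration from below by the functional of the polytope. For this we use filtrations and their concave transforms \cite{WN,BC,Sz,CS}, together with Mumford's argument for the Chow stability of curves \cite{Mu}. We then show that the invariant vanishes only for degenerations obtained by rescaling the components of $e$ (Theorem~\ref{t:criterion}). This is the main step, and its technical part is in Appendix~\ref{a:rigidity}.

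In the final Section~\ref{s:examples}, three choices of $e$ give the following result.

\begin{thm}\label{t:main} \
\begin{enumerate}
\item[\rm(a)] For every $n\ge4$ there is a K-polystable polarized manifold $(X,L)$ of dimension $n$ with
$$\Aut^0(X,L)=\Aut^0(X)\cong\C^{n-3}\rtimes{\rm GL}(n-3,\C).$$
\item[\rm(b)] There is a K-semistable polarized fourfold whose test configurations have uncountably many pairwise non-isomorphic smooth K-polystable central fibres.
\item[\rm(c)] There are two smooth families of polarized fivefolds over $\C$ which are isomorphic over $\C^\times$ and whose fibres over $0$ are not isomorphic, such that every fibre of either family is K-stable with finite automorphism group.
\end{enumerate}
In particular, Conjectures~\ref{c:reductive} and \ref{c:moduli} are false.
\end{thm}

Here is the simplest example. Let $C$ be an elliptic curve, $M$ a line bundle of degree $2$ on $C$, and $P\in{\rm Pic}^0(C)$ a line bundle of infinite order. Let $h_0,h_1$ be a basis of $H^1(C,M^{-1})$, and let
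$$0\to\cO_{\PP^1}(4)\to\cE'\to M\to0$$
be the extension on $C\times\PP^1$ with class $h_0y_0^4+h_1y_1^4$. Then
\begin{equation}\label{e:example}
X=\PP(\cE'\oplus M),\qquad L=\cO_X(5)\otimes\cO_{\PP^1}(1)\otimes P^{5}
\end{equation}
is K-polystable, and $\Aut^0(X)=\C\rtimes\C^\times$.

We note finally that the manifolds in (a) carry no CSCK metric in any K\"ahler class. No irrational number is involved: the degenerations that ought to destabilize them have smooth central fibres and rational polarizations, and fail only to be semiample. Theorem~\ref{t:main} does not affect the versions of the conjectures for uniform stability, and it leaves Conjecture~\ref{c:reductive} open in dimensions $2$ and $3$.

\section{The K-stability of a polarized manifold}\label{s:K}

\subsection{Test configurations and filtrations}
We follow \cite{BHJ}. Let $X$ be a smooth complex projective variety of dimension $n$ and $L$ an ample $\Q$-line bundle. A \emph{test configuration} $(\cX,\cL)$ is a normal variety, flat and projective over the $t$-line $\C$, with a relatively ample $\Q$-line bundle, a lift of the standard $\C^\times$-action, and an equivariant identification with $(X,L)\times\C^\times$ over $\C^\times$. We write $Y$ for its central fibre. Throughout, degrees $k,l$ run over the multiples of a fixed, sufficiently divisible integer $k_0$.

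Let $R_k=H^0(X,kL)$ and $d_k=\dim R_k$. For $0\ne s\in R_k$, let $\lambda(s)$ be the largest integer $\lambda$ such that $t^{-\lambda}s$ extends to a section of $k\cL$. Then
$$\lambda(ss')\ge\lambda(s)+\lambda(s'),\qquad\lambda(s)=O(k).$$
The subspaces $\cF^\lambda R_k=\{s:\lambda(s)\ge\lambda\}$ form a filtration. Its graded ring $A=\bigoplus A_{k,\lambda}$ embeds in $\bigoplus H^0(Y,k\cL)$, with equality in large degrees.

If $Y$ is integral, then $\lambda$ is additive on products and extends to rational sections. In degree $0$ it gives a valuation $v$ of $\C(X)$, and
\begin{equation}\label{e:gauss}
\ord_Y\Big(\sum f_it^i\Big)=\min_i\,(v(f_i)+i),\qquad f_i\in\C(X).
\end{equation}

\subsection{The Donaldson--Futaki invariant}
Put $w_k=\sum_\lambda\lambda\dim A_{k,\lambda}$. The Donaldson--Futaki invariant is defined by the expansion
$$\frac{w_k}{kd_k}=F_0-\frac{\DF(\cX,\cL)}{2k}+O(k^{-2}).$$
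On the natural compactification over $\PP^1$, the formulae of Wang and Odaka (see \cite[\S3]{BHJ}) read
\begin{equation}\label{e:intersection}
F_0=\frac{\bar\cL^{n+1}}{(n+1)L^n},\qquad
\DF(\cX,\cL)=\frac{K_{\bar\cX/\PP^1}\cdot\bar\cL^n-nF_0\,K_X\cdot L^{n-1}}{L^n}.
\end{equation}

\begin{defn}
The pair $(X,L)$ is \emph{K-semistable} if $\DF\ge0$ for all test configurations. It is \emph{K-polystable} if, in addition, equality holds only for products, that is, when $\cX\cong X\times\C$ with a diagonal action. It is \emph{K-stable} if equality holds only for products in which the action on $X$ is trivial.
\end{defn}

No equivariance under automorphisms of $X$ is imposed on the test configurations.

\section{Toric bundles over a curve and their polytopes}\label{s:bundles}

\subsection{The manifolds $X_e$}
Fix integers $r\ge2$, $m\ge1$, $g\ge1$, $q\ge1$ and a rational number $c>0$. Put $N=r+m$ and $n=N+1$. Let $C$ be a smooth projective curve of genus $g$, with function field $\K$. Let $P\in{\rm Pic}^0(C)$ be \emph{of infinite order}, and let $\cM=M_1\oplus\dots\oplus M_r$ be a sum of line bundles of degree $q$ on $C$. Let $B=(\PP^1)^m$, $\cO_B(1)=\cO(1,\dots,1)$ and $\Pi=H^0(B,\cO_B(4))$. We omit pull-backs from the notation.

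An element $e\in H^1(C,\cM^*)\otimes\Pi$ defines an extension on $C\times B$,
$$0\to\cO_B(4)\to\cE_e\to\cM\to0.$$
We consider the $n$-fold of rank one quotients of $\cE_e$, with a $\Q$-line bundle:
$$X_e=\PP(\cE_e),\qquad L_e=\cO_{X_e}(1)+c\,\cO_B(1)+P.$$
We call $e$ \emph{free} if it has no zero as a section of $H^1(C,\cM^*)\otimes\cO_B(4)$ over $B$.

\begin{lemma}\label{l:ample}
The bundle $L_e$ is nef. If $e$ is free, it is ample. Otherwise it is not semiample.
\end{lemma}

\begin{proof}
The bundle $\cE_e$ is an extension of nef bundles, so $\cO_{X_e}(1)$ and $L_e$ are nef. Let $y\in B$, and let $Q\ne0$ be a quotient bundle of $\cE_e|_{C\times y}$ of degree $\le0$. Non-zero quotients of $\cM$ have positive degree. Hence the map $\cO_C\to Q$ is an isomorphism, and $e(y)=0$.

If $e$ is free, Hartshorne's criterion \cite{Har} therefore shows that every $\cE_e|_{C\times y}$ is ample. So $\cO_{X_e}(1)$ is nef and is ample over $B$, which implies that $L_e$ is ample. If $e(y)=0$, the quotient $\cE_e|_{C\times y}\to\cO_C$ gives a copy of $C$ in $X_e$ on which $kL_e$ restricts to $P^k$. This bundle has no non-zero section.
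\end{proof}

The projection $\rho:X_e\to C$ is a locally trivial bundle with toric fibre $\PP(\cO_B(4)\oplus\cO_B^r)$. Choose affine coordinates $y_1,\dots,y_m$ on the factors of $B$. Then $\Pi$ has the basis $y^\beta$, $0\le\beta_j\le4$, and $e$ has components
$$e_i=\sum_\beta e_{i\beta}\,y^\beta,\qquad e_{i\beta}\in H^1(C,M_i^{-1}).$$
Local frames of the $M_i$ and local splittings of $\cE_e$ give fibre coordinates $z_1,\dots,z_r$, with transition maps
\begin{equation}\label{e:transition}
z_i\mapsto g_iz_i+\sum_\beta f_{i\beta}\,y^\beta .
\end{equation}
Here $g_i$ is a transition function of $M_i$, and the cocycle $f_{i\beta}$ represents $e_{i\beta}$.

For $\mu=(\alpha,\beta)\in\R^r\times\R^m$ put $x=x(\mu)=\sum\alpha_i$, and write $\chi^\mu=z^\alpha y^\beta$. The polytope of the fibre is
$$\Delta=\{\mu:\ \alpha_i\ge0,\ \ x\le1,\ \ 0\le\beta_j\le c+4(1-x)\}.$$
Put $\Delta_k=k\Delta\cap\Z^N$. In a local frame of $P$, the sheaf $\cR_k=\rho_*(kL_e)$ consists of the polynomials $\sum_{\mu\in\Delta_k}h_\mu\chi^\mu$ with $h_\mu\in\cO_C$.

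Order the monomials lexicographically, with $z_1>\dots>z_r>y_1>\dots>y_m$. Let $\ell(s)$ be the largest exponent occurring in a polynomial $s\ne0$. By \eqref{e:transition}, $\ell(s)$ does not depend on the chart. The coefficient of $\chi^\mu$, for $\mu=\ell(s)$, is a section of
$$D_{k,\mu}=P^k\otimes M_1^{\alpha_1}\otimes\dots\otimes M_r^{\alpha_r},\qquad\deg D_{k,\mu}=qx(\mu).$$
Thus $\cR_k$ has a filtration with quotients $D_{k,\mu}$. The induced graded pieces of $R_k=H^0(C,\cR_k)$ are subspaces $V_{k,\mu}\subset H^0(D_{k,\mu})$. They satisfy
\begin{equation}\label{e:complete}
\sum_{\mu\in\Delta_k}\big(h^0(D_{k,\mu})-\dim V_{k,\mu}\big)\le\sum_{\mu\in\Delta_k}h^1(D_{k,\mu})=O(k^m).
\end{equation}
Indeed, $d_k$ is at least the Euler characteristic of $\cR_k$, and $h^1(D_{k,\mu})=0$ unless $qx(\mu)\le2g-2$.

\subsection{Stability of the weighted polytope}
Let $d\mu$ be the Lebesgue measure, and let $d\nu$ be the measure on $\partial\Delta$ normalized on each facet by the lattice. We define
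$$\Lambda(f)=\int_{\partial\Delta}f\,qx\,d\nu-\int_\Delta f\,({\bf s}\,qx+2g-2)\,d\mu ,$$
where the constant ${\bf s}$ is fixed by $\Lambda(1)=0$. We also introduce the polytope
$$\hat\Delta=\{(\mu,u):\mu\in\Delta,\ 0\le u\le qx(\mu)\}\subset\R^n.$$
For $g=1$, $\Lambda$ is the functional of \cite[\S3.1]{AAS} on $\hat\Delta$, with constant interior density and with measure zero on the facets $u=0$ and $u=qx$, applied to functions of $\mu$.

\begin{defn}
The data $(r,m,c,g,q)$ are \emph{stable} if $\Lambda(f)\ge0$ for every continuous convex function $f$ on $\Delta$, with equality exactly when $f$ is affine.
\end{defn}

This condition depends on $g$ and $q$ only through $(g-1)/q$.

\begin{prop}\label{p:stable}
The data $(2,1,\frac15,1,q)$ are stable for every $q$. For any $r\ge2$ and $m\ge1$, there are stable data with $g\ge2$ and $q$ arbitrarily large.
\end{prop}

The proof is given in Appendix~\ref{a:stable}.

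\section{Test configurations with vanishing Donaldson--Futaki invariant}\label{s:criterion}

In this section $e$ is free, $(X,L)=(X_e,L_e)$, and $(\cX,\cL)$ is any test configuration.

\subsection{A lower bound for the Donaldson--Futaki invariant}
Give $V_{k,\mu}$ the filtration induced by $\cF$. Thus $\cF^\lambda V_{k,\mu}$ consists of zero and the leading coefficients of the sections $s\in\cF^\lambda R_k$ with $\ell(s)=\mu$. These filtrations are multiplicative, and their total weights $w_{k,\mu}$ add up to $w_k$.

Fix $p\in C$. If $s\in R_k$ has leading term $h\chi^\mu$, we call $\gamma(s)=(\mu,\ord_ph)$ its \emph{value}. The value is additive on products. It defines a complete flag in $R_k$, by ordering first according to $\mu$ and then according to $-\ord_ph$. By \eqref{e:complete}, all but $O(k^{n-1})$ lattice points of $k\hat\Delta$ are values. So $\hat\Delta$ is an Okounkov body of $L$.

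Let $\hat G$ be the least upper semicontinuous concave function on $\hat\Delta$ such that
\begin{equation}\label{e:Ghat}
\lambda(s)\le k\,\hat G(\gamma(s)/k)\qquad\text{for all $k$ and all }0\ne s\in R_k.
\end{equation}
It is bounded, and it is continuous because $\hat\Delta$ is a polytope \cite[Thm.~10.2]{Ro}. It is the concave transform of \cite{WN,BC}, so that
\begin{equation}\label{e:F0}
F_0\Vol(\hat\Delta)=\lim_k k^{-n-1}w_k=\int_{\hat\Delta}\hat G .
\end{equation}
We introduce the continuous functions
$$G(\mu)=\int_0^1\hat G(\mu,\theta qx)\,d\theta,\qquad G^+(\mu)=\max_{0\le\theta\le1}\hat G(\mu,\theta qx).$$
The function $G$ is concave, since $x$ is affine.

\begin{prop}\label{p:bound}
We have $\displaystyle\Vol(\hat\Delta)\DF(\cX,\cL)\ge\Lambda(-G)+g\int_\Delta(G^+-G)\,d\mu$.
\end{prop}

We need two lemmas. The first adapts the argument of \cite[\S4]{Mu}.

\begin{lemma}\label{l:curve}
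Suppose that $\delta:=qx(\mu)\ge8g$ and $V_{k,\mu}=H^0(D_{k,\mu})$. Then
$$w_{k,\mu}\le(\delta+1-g)\,kG(\mu/k)-\tfrac g2\,k\,(G^+-G)(\mu/k).$$
\end{lemma}

\begin{proof}
Write $D=D_{k,\mu}$, and let $\psi(u)=k\hat G(\mu/k,u/k)$ for $0\le u\le\delta$. Let $\lambda_0\ge\dots\ge\lambda_{\delta-g}$ be the weights of $V_{k,\mu}$. Choose a subspace $U_i\subset\cF^{\lambda_i}V_{k,\mu}$ of dimension $i+1$. It generates an invertible subsheaf $D_i\subset D$. By the theorems of Clifford and Riemann--Roch,
$$\deg D_i\ge u_i:=\min(2i,i+g).$$

Since $\delta\ge2g+1$, the bundle $D$ is normally generated. Hence $V_{jk,j\mu}=H^0(jD)\supset H^0(jD_i)$ for all $j\ge1$. As $\bigoplus_jH^0(jD_i)$ is a finite module over ${\rm Sym}\,U_i$, we obtain
$$H^0(jD_i)\subset\cF^{j\lambda_i-O(1)}V_{jk,j\mu}\qquad(j\to\infty).$$
The elements of $H^0(jD_i)$ have at least $ju_i+1-g$ different vanishing orders at $p$. Letting $j\to\infty$ in \eqref{e:Ghat}, we see that $\psi\ge\lambda_i$ on a closed interval of length $u_i$.

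Let $\psi^*(u)$ be the maximum of $\min_I\psi$ over the closed intervals $I\subset[0,\delta]$ of length $u$. This is the decreasing rearrangement of $\psi$. It is concave, its mean is $\bar\psi=kG(\mu/k)$, and $\psi^*(0)=kG^+(\mu/k)$. We have shown that $\lambda_i\le\psi^*(u_i)$.

The $u_i$ are the integers in $[0,\delta]$ other than $1,3,\dots,2g-1$. By concavity, $\sum_{u=0}^\delta\psi^*(u)\le(\delta+1)\bar\psi$. Each of the $g$ omitted terms is at least
$$\psi^*(\delta/4)\ge\tfrac12\big(\psi^*(0)+\psi^*(\delta/2)\big)\ge\tfrac12\big(\psi^*(0)+\bar\psi\big).$$
The lemma follows by subtraction.
\end{proof}

\begin{lemma}\label{l:sum}
For any continuous concave function $G$ on $\Delta$,
$$\sum_{\mu\in\Delta_k}x(\mu)G(\mu/k)\le k^{N+1}\int_\Delta xG\,d\mu+\frac{k^N}2\int_{\partial\Delta}xG\,d\nu+o(k^N).$$
\end{lemma}

\begin{proof}
By \cite[Ch.~III]{KKMS}, we may assume that $k_0\Delta$ has a unimodular triangulation. Then $k\Delta$ is a union of a fixed number of simplices, each lattice equivalent to $S=\{k/k_0\ge u_1\ge\dots\ge u_N\ge0\}$. The hyperplanes $u_i\in\Z$ and $u_i-u_j\in\Z$ triangulate $\R^N$ and $S$. Let $\theta_\mu$ be the piecewise affine function equal to $1$ at the vertex $\mu$ and to $0$ at the other vertices. It has integral $1$ and is symmetric about $\mu$.

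By concavity, $\sum_\mu G(\mu/k)\theta_\mu\le G(\cdot/k)$ on $S$. Multiply by $x\ge0$ and integrate. The integral $\int_Sx\theta_\mu$ equals $x(\mu)$ if $\mu$ is interior to $S$. It equals $\frac12x(\mu)+O(1)$ if $\mu$ is interior to a facet, and it is $O(k)$ for the remaining $O(k^{N-2})$ points. Summing over the simplices gives
$$\sum_{\mu\in\Delta_k}x(\mu)G(\mu/k)-\frac12\sum_{\mu\in\Delta_k\cap\,\partial(k\Delta)}x(\mu)G(\mu/k)\le k^{N+1}\int_\Delta xG\,d\mu+O(k^{N-1}).$$
The second sum, divided by $k^N$, is a Riemann sum for $\int_{\partial\Delta}xG\,d\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bound}]
For affine $G$, the inequality of Lemma~\ref{l:sum} is an equality with error $O(k^{N-1})$, by the usual Euler--Maclaurin formula (see \cite[\S3.1]{AAS}). Together with \eqref{e:complete} and $\Lambda(1)=0$, this gives
$$d_k=\Vol(\hat\Delta)\big(k^n+\tfrac12{\bf s}\,k^{n-1}\big)+O(k^{n-2}).$$
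Since $\int_{\hat\Delta}\hat G=\int_\Delta qxG\,d\mu$, Lemma~\ref{l:sum} and \eqref{e:F0} yield
\begin{equation}\label{e:sum}
\sum_{\mu\in\Delta_k}(qx(\mu)+1-g)\,kG(\mu/k)\le F_0kd_k+\tfrac12k^n\Lambda(G)+o(k^n).
\end{equation}
By \eqref{e:complete}, the hypotheses of Lemma~\ref{l:curve} fail for only $O(k^m)$ exponents. For each of them, both sides of its inequality are $O(k^2)$. As $m+2\le n-1$, summation gives
$$w_k-F_0kd_k\le\tfrac12k^n\Big(\Lambda(G)-g\int_\Delta(G^+-G)\,d\mu\Big)+o(k^n).$$
The left side is $-\frac12\Vol(\hat\Delta)\DF(\cX,\cL)k^n+O(k^{n-1})$.
\end{proof}

For an affine function $\eta$ on $\R^N$, we write $\eta_k(\mu)=k\eta(\mu/k)$. This is a linear form in $(k,\mu)$.

\begin{cor}\label{c:semistable}
Suppose that the data are stable. Then $(X,L)$ is K-semistable. If $\DF(\cX,\cL)=0$, there is an affine function $\eta$ such that
\begin{gather}
\lambda(s)\le\eta_k(\ell(s))\qquad\text{for all }0\ne s\in R_k,\label{e:upper}\\
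\sum_{\mu\in\Delta_k}\eta_k(\mu)\dim V_{k,\mu}-w_k=O(k^{n-1}).\label{e:defect}
\end{gather}
\end{cor}

\begin{proof}
Both terms in Proposition~\ref{p:bound} are non-negative. If they vanish, then $\eta:=G$ is affine and $\hat G(\mu,u)=\eta(\mu)$, which gives \eqref{e:upper}. In this case \eqref{e:sum} is an equality with error $O(k^{n-1})$, and $\Lambda(\eta)=0$. Also $w_k=F_0kd_k+O(k^{n-1})$. Now \eqref{e:defect} follows from \eqref{e:complete}.
\end{proof}

\subsection{Linear degenerations}
Choose affine coordinates $y_j$ on the factors of $B$, and a decomposition of $\cM$ into line bundles isomorphic to the $M_i$. These need not be the original choices. Let $\xi=(\xi_1,\dots,\xi_r,\xi')\in\Z^r\times\Z^m$. Suppose that there is an atlas \eqref{e:transition} in which $f_{i\beta}=0$ whenever $\xi'\cdot\beta<\xi_i$. This is possible exactly when
\begin{equation}\label{e:limit}
e_{i\beta}=0\qquad\text{whenever }\xi'\cdot\beta<\xi_i.
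\end{equation}
In the coordinates $t^{-\xi_i}z_i$ and $t^{-\xi'_j}y_j$ on $X\times\C^\times$, the transition maps extend over $t=0$. We obtain a smooth $\C^\times$-equivariant family $(\cX_\xi,\cL_\xi)$ over $\C$, with fibres $(X_{e(t)},L_{e(t)})$, where
$$e(t)_{i\beta}=t^{\xi'\cdot\beta-\xi_i}e_{i\beta}.$$

\begin{defn}
We call $(\cX_\xi,\cL_\xi)$ a \emph{linear degeneration}, and $e(0)$ its \emph{limit}.
\end{defn}

The valuation of its central fibre is \emph{monomial of weight $\xi$}, which means that
$$v\Big(\sum h_\mu\chi^\mu\Big)=\min\{\xi\cdot\mu:h_\mu\ne0\},\qquad h_\mu\in\K.$$
If $e(t)$ is constant, the degeneration is a product. Indeed, the $f_{i\beta}$ with $\xi'\cdot\beta>\xi_i$ are then coboundaries. They can be removed by substitutions $z_i\mapsto z_i+hy^\beta$, which extend over $t=0$.

By an \emph{elementary change of coordinates} at $p\in C$ we mean one of
$$y_j\mapsto y_j+h,\qquad z_i\mapsto z_i+hz_{i'}\ \ (i'>i),\qquad z_i\mapsto z_i+hy^\beta\ \ (y^\beta\in\Pi),$$
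with $h\in\cO_{C,p}$. Such changes preserve leading terms and the description of the stalk $\cR_{k,p}$ by polynomials. The following result is proved in Appendix~\ref{a:rigidity}.

\begin{prop}\label{p:rigidity}
Suppose that the data are stable and $\DF(\cX,\cL)=0$. Then $Y$ is integral. Moreover, there is $\xi\in\Z^N$ such that, at every $p\in C$, the valuation $v$ becomes monomial of weight $\xi$ after finitely many elementary changes of coordinates.
\end{prop}

\begin{thm}\label{t:criterion}
Suppose that the data are stable and $e$ is free. Then $(X_e,L_e)$ is K-semistable. Up to the choice of linearization, its test configurations with $\DF=0$ are exactly the linear degenerations with free limit.
\end{thm}

\begin{proof}
K-semistability is part of Corollary~\ref{c:semistable}. A linear degeneration with free limit is a test configuration, by Lemma~\ref{l:ample}. Its invariant is a Futaki invariant of the K-semistable manifold $X_{e(0)}$, and therefore vanishes. Conversely, suppose that $\DF(\cX,\cL)=0$, and apply Proposition~\ref{p:rigidity}.

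\smallskip\noindent{\bf Step 1. The valuation comes from a linear degeneration.}
At every $p$ there is $h\in\cO_{C,p}$ with $v(y_j+h)=\xi'_j$. If $\xi'_j\le0$, then $v$ remains monomial when $y_j+h$ is replaced by $y_j$. If $\xi'_j>0$, then $h$ is unique, since $v$ is trivial on $\K$. It is thus regular on all of $C$, hence constant. After constant translations, we may therefore use the same $y_j$ at all points.

The local functions $z_i$ and $y^\beta\in\Pi$ span a vector bundle $\cZ$ on $C$, with an exact sequence
$$0\to\cO_C\otimes\Pi\to\cZ\to\cM\to0.$$
The subsheaf $\cZ^\lambda=\{v\ge\lambda\}$ is locally spanned by the modified $z_i$ and the $y^\beta$ of weight $\ge\lambda$. Let $\cM^\lambda$ be its image in $\cM$. Elementary changes are unipotent and triangular, so the projection $\cM^\lambda\to\bigoplus_{\xi_i\ge\lambda}M_i$ is an isomorphism. Let $M_i'\subset\cM^{\xi_i}$ be the preimage of $M_i$. Then $\cM^\lambda=\bigoplus_{\xi_i\ge\lambda}M'_i$ for all $\lambda$.

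Take as new coordinates local sections of $\cZ^{\xi_i}$ which lift frames of $M_i'$. This change and its inverse respect the filtration of $\cZ$, so $v$ is still monomial of weight $\xi$. The transition maps now have the form \eqref{e:transition}, and involve only the $y^\beta$ with $\xi'\cdot\beta\ge\xi_i$. Hence $v$ is the valuation of a linear degeneration $\cX_\xi$.

\smallskip\noindent{\bf Step 2. The limit is free.}
The families $\cX$ and $\cX_\xi$ have integral central fibres with the same valuation. By \eqref{e:gauss}, they are isomorphic in codimension one. After a change of linearization, $\cL$ corresponds to $\cL_\xi$. On a common resolution, the two pull-backs differ by a divisor which is exceptional over both families. Both bundles are nef over $\C$, by Lemma~\ref{l:ample}. The negativity lemma \cite[Lem.~3.39]{KM}, applied on each side, shows that this divisor is zero.

Thus $\cL_\xi$ is semiample, and so is $L_{e(0)}$. By Lemma~\ref{l:ample}, $e(0)$ is free and $\cL_\xi$ is ample. Two ample families with the same section ring coincide, so $\cX=\cX_\xi$.
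\end{proof}

\section{Explicit K-polystable projective bundles}\label{s:examples}

\subsection{Isomorphisms}

\begin{lemma}\label{l:iso}
Any isomorphism $X_e\to X_{e'}$ covers an automorphism $\sigma\times\tau$ of $C\times B$. It is induced by an isomorphism $(\sigma\times\tau)^*\cE_{e'}\cong\cE_e$ which preserves $\cO_B(4)$. In particular $\sigma^*\cM\cong\cM$, and only finitely many $\sigma$ have this property.
\end{lemma}

\begin{proof}
The fibres of $\rho$ are rational and $g\ge1$, so the isomorphism covers some $\sigma\in\Aut(C)$. The nef cone of a fibre is spanned by $\cO(1)$, which is big, and by the classes of the factors of $B$, which are not. The latter are therefore permuted, and the isomorphism descends to $C\times B$. The resulting map $C\to\Aut(B)$ is constant, because its target is affine.

It follows that $(\sigma\times\tau)^*\cE_{e'}\cong\cE_e\otimes Q$ for a line bundle $Q$. Comparing determinants on $B$ shows that $Q$ comes from $C$. Since $\Hom(\cO_B(4),\cO_B)=0$, the line subbundles correspond, and $Q$ is trivial. The last claim is clear for $g\ge2$. For $g=1$ it holds because $\deg\cM\ne0$.
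\end{proof}

\subsection{Non-reductive automorphism groups}

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
By Proposition~\ref{p:stable}, there are stable data with $m=1$, $r=n-2$ and $q\ge2$. Let all the $M_i$ be equal to one bundle $M$. The space $H=H^1(C,M^{-1})$ has dimension $q+g-1\ge2$, so there is $\epsilon\in H\otimes\Pi$ without zeros. Take
$$e=(\epsilon,0,\dots,0).$$
Then $\cE_e=\cE'\oplus M^{\oplus(r-1)}$, where $\cE'$ is the rank two extension with class $\epsilon$. The data $(2,1,\frac15,1,2)$ give the example \eqref{e:example}.

Consider a linear degeneration with free limit. In the corresponding coordinates, $e_{i\beta}=a_i\epsilon_\beta$ for some non-zero vector $(a_i)\in\C^r$. We have $\epsilon_0\ne0$ and $\epsilon_4\ne0$, since $\epsilon$ does not vanish at $y=0$ or at $y=\infty$. So \eqref{e:limit} says that
$$\xi_i\le\min(0,4\xi')\qquad\text{whenever }a_i\ne0.$$
The limit does not vanish at $0$ or at $\infty$. Hence, among these indices, one has $\xi_i=0$ and one has $\xi_i=4\xi'$. This forces $\xi'=0$.

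Fix $i$ with $a_i\ne0$ and $\xi_i=0$. For every other $j$ with $a_j\ne0$, replace $z_j$ by $z_j-(a_j/a_i)z_i$. This does not change the degeneration, because $\xi_j\le\xi_i$. Now $e_i$ is the only non-zero component, and $e(t)$ is constant. The degeneration is thus a product. By Theorem~\ref{t:criterion}, $(X_e,L_e)$ is K-polystable.

It remains to compute the group. In Lemma~\ref{l:iso}, an element of $\Aut^0(X_e)$ has $\sigma=1$, and its $\tau$ preserves the non-constant map $[\epsilon]:\PP^1\to\PP^{\dim H-1}$. Hence $\tau=1$ by connectedness. The non-split extension $\cE'$ satisfies
$${\rm End}(\cE')=\C,\qquad\Hom(M,\cE')=0,\qquad\Hom(\cE',M)=\C,$$
because there is no non-zero map between $M$ and $\cO_B(4)$ in either direction. We conclude that
$$\Aut^0(X_e)=\Aut(\cE_e)/\C^\times\cong\C^{r-1}\rtimes{\rm GL}(r-1,\C),$$
and this group preserves $L_e$.
\end{proof}

\subsection{K-polystable degenerations are not unique}

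\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
Take the data $(2,1,\frac15,1,4)$, with $M_1=M_2=M$. Let $h_0,\dots,h_3$ be a basis of $H=H^1(C,M^{-1})$, and put
$$\epsilon=h_0+h_1y^4,\qquad\epsilon'=h_2+h_3y^4,\qquad e=(\epsilon,\epsilon').$$
Then $e$ is free, so $(X_e,L_e)$ is K-semistable. For each $a\in\C$, a change of the decomposition of $\cM$ turns $e$ into $(\epsilon+a\epsilon',\epsilon')$. The weight $\xi=(0,-1,0)$ then gives a linear degeneration with free limit $(\epsilon+a\epsilon',0)$. Its central fibre is K-polystable, by the previous proof.

By Lemma~\ref{l:iso}, the isomorphism class of this fibre determines the plane $\langle h_0+ah_2,\,h_1+ah_3\rangle\subset H$ up to finitely many possibilities. Each class therefore occurs for only finitely many $a$.
\end{proof}

\subsection{K-stable limits are not unique}

\begin{proof}[Proof of Theorem~\ref{t:main}(c)]
Take stable data with $r=m=2$, $g\ge2$ and $q\ge2$. Choose $M_2$ not isomorphic to $\sigma^*M_1$ for any $\sigma\in\Aut(C)$. The decomposition of $\cM$ is then unique. Choose independent elements $h_0,h_1,h_2$ of $H^1(M_1^{-1})$ and independent elements $h'_0,h'_1,h'_2$ of $H^1(M_2^{-1})$. For $(a,a')\in\C^2\setminus\{0\}$, define $e^{a,a'}=(e_1,e_2)$ by
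$$e_1=h_0+a\,(h_1y_1^4+h_2y_2^4),\qquad e_2=h_0'\,y_1^4y_2^4+a'(h_1'y_1^4+h_2'y_2^4).$$
The zero set of $e_1$ is the point $(\infty,\infty)$ if $a\ne0$, and the union of the two rulings through this point if $a=0$. The same holds for $e_2$, with $a'$ and the point $(0,0)$. Hence $e^{a,a'}$ is free.

We claim that a linear degeneration with free limit has $\xi=0$, in any coordinates. The limit is non-zero at the four points with $y_1,y_2\in\{0,\infty\}$. Therefore each of the numbers
$$0,\qquad4\xi'_1,\qquad4\xi'_2,\qquad4\xi'_1+4\xi'_2$$
equals $\xi_1$ or $\xi_2$. If $\xi'_1\xi'_2\ne0$, at least three of them are distinct, which is impossible.

Suppose that exactly one $\xi'_j$ is non-zero, say $\xi'_1$. Then $\{\xi_1,\xi_2\}=\{0,4\xi'_1\}$. Let $\xi_i$ be the larger of the two. By \eqref{e:limit}, $e_i$ has the form $f(y_2)$ or $y_1^4f(y_2)$, and it equals its own limit. It vanishes on one of the rulings $y_1=0$, $y_1=\infty$. The limit of the other component vanishes on the other ruling, so $f$ has no zero. The zero set of $e_i$ is thus a single ruling, a contradiction.

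Hence $\xi'=0$, and $\xi_1,\xi_2\le0$ by \eqref{e:limit}. Each of $e_1,e_2$ has a zero, so both must survive in the limit. This gives $\xi=0$. By Theorem~\ref{t:criterion}, the manifold defined by $e^{a,a'}$ is K-stable.

One of $[e_1]$, $[e_2]$ is a generically finite rational map from $B$ to $\PP^2$. In Lemma~\ref{l:iso}, an automorphism with $\sigma=1$ preserves this map, which leaves finitely many $\tau$. Moreover $\Aut(\cE_e)=\C^\times$, because $M_1\not\cong M_2$ and $e_1,e_2\ne0$. So the automorphism group is finite.

Consider now the families defined by $e^{1,t^4}$ and $e^{t^4,1}$, for $t\in\C$. For $t\ne0$, substituting $ty_j$ for $y_j$ and dividing the second component by $t^8$ turns the first class into the second. The polarized families are therefore isomorphic over $\C^\times$. By Lemma~\ref{l:iso} and the choice of $M_2$, the dimension of the span of the coefficients of $e_1$ is an invariant of $X_e$. It is $3$ for $e^{1,0}$ and $1$ for $e^{0,1}$. Hence the fibres over $0$ are not isomorphic.
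\end{proof}

\appendix

\section{Proof of Proposition~\ref{p:rigidity}}\label{a:rigidity}

Let $\eta$ be as in Corollary~\ref{c:semistable}, and let $\xi$ be its linear part. A non-zero section $s\in R_k$ is called \emph{sharp} if $\lambda(s)=\eta_k(\ell(s))$. For sections of the same degree we write $s\sim s'$ if $\lambda(s-s')>\lambda(s)$. We say that a property holds for \emph{most} $\mu\in\Delta_k$ if it fails for $o(k^N)$ of them.

\subsection{Sharp sections}\label{ss:sharp}
The inequality \eqref{e:upper} has two immediate consequences.
\begin{enumerate}
\item[(S1)] If $s$ and $s'$ are sharp, then $ss'$ is sharp and $\lambda(ss')=\lambda(s)+\lambda(s')$.
\item[(S2)] If $s$ is sharp and $s'\sim s$, then $\ell(s')\ge\ell(s)$. Otherwise $s-s'$ would violate \eqref{e:upper}.
\end{enumerate}

For each value $\gamma$ on $R_k$, choose a section $s_\gamma$ with this value and with $\lambda(s_\gamma)$ maximal. The $s_\gamma$ form a basis of $R_k$ adapted to $\cF$, so their classes form a basis of $A_k$. By \eqref{e:upper} and \eqref{e:defect}, the numbers $\eta_k(\ell(s_\gamma))-\lambda(s_\gamma)$ are non-negative, and their sum is $O(k^{n-1})$.

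It follows that $\eta_k(\mu)$ is an integer on $k_0\Z\times\Z^N$. Indeed, suppose that $\eta_l(\mu')\notin\Z$. Then one of $\eta_k(\mu)$ and $\eta_{k+l}(\mu+\mu')$ is always at a definite distance from $\Z$. The sums in degrees $k$ and $k+l$ would then add up to at least a positive multiple of $k^n$. Thus $\xi\in\Z^N$, and we obtain:
\begin{enumerate}
\item[(S3)] All but $O(k^{n-1})$ of the $s_\gamma$ are sharp. In particular, most $\mu\in\Delta_k$ are leading exponents of sharp sections, and the points $\gamma(s)/k$, for $s$ sharp, are dense in $\hat\Delta$.
\end{enumerate}
By \eqref{e:upper} and (S3), $\eta$ does not depend on the point $p$ used to define $\gamma$. So (S3) holds for every $p\in C$, with the same notion of sharpness.

\subsection{The central fibre is integral}\label{ss:integral}
The classes of the $s_\gamma$ with $\lambda(s_\gamma)=\lambda$, ordered by their values, define a complete flag in $A_{k,\lambda}$. The \emph{position} of a non-zero element of $A_{k,\lambda}$ is the highest $\gamma$ occurring in its expansion. If this $s_\gamma$ is sharp, the element has a sharp lift, namely the same combination of basis sections. A graded subspace of $A_k$ of dimension $d$ contains homogeneous elements in $d$ different positions.

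Let $a\in A$ be non-zero and bihomogeneous. Since $Y$ is a Cartier divisor in a normal variety, it has no embedded components. The support of $a$ therefore has dimension $n$, and $\dim aA_l$ grows like $l^n$. By (S3), the ideal $aA$ contains the class of a sharp section. By (S1), the product of two such ideals is non-zero. Hence $A$ is a domain and $Y$ is integral. From now on $\lambda$ and $\sim$ are also applied to rational sections.

\subsection{A valuation of higher rank}
We claim that for every non-zero rational section $f$ of $kL$, $k\ge0$, there are sharp sections $s,s'$ with
\begin{equation}\label{e:ratio}
fs'\sim s .
\end{equation}
By (S1) and taking quotients, it is enough to treat $f\in R_k$. Multiplication by the class of $f$ embeds each $A_{l,\lambda}$ in $A_{k+l,\lambda+\lambda(f)}$. This gives a second complete flag in $A_{l,\lambda}$. Choose bases adapted to both flags. The resulting $d_l$ elements have distinct positions, and so do their images. By (S3), for large $l$ one of these elements has a sharp lift, as does its image. This proves the claim.

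We define
$$\hat\ell(f)=\ell(s)-\ell(s')\in\Z^N.$$
By (S1) and (S2), this does not depend on the choices in \eqref{e:ratio}. It depends only on the class of $f$ under $\sim$, it is additive on products, and it equals $\ell(f)$ if $f$ is sharp. Moreover,
\begin{equation}\label{e:hat}
\lambda(f)=\eta_k(\hat\ell(f)).
\end{equation}
Suppose that $f_1$, $f_2$ and $f_3=f_1+f_2$ have the same $\lambda$. By (S1), we can find one sharp $s'$ and sharp $s_i$ with $f_is'\sim s_i$. Then $s_3\sim s_1+s_2$, and (S2) gives $\hat\ell(f_3)\le\max(\hat\ell(f_1),\hat\ell(f_2))$. Consequently $(\lambda,-\hat\ell)$, ordered lexicographically, is a valuation.

\begin{lemma}\label{l:horizontal}
The valuation $(\lambda,-\hat\ell)$ is trivial on $\K$.
\end{lemma}

\begin{proof}
Since $g\ge1$, there is a connected \'etale double cover $\tilde C\to C$. Let $\iota$ be its involution. The manifold $\tilde X=X\times_C\tilde C$, with the pull-back of $L$, is again one of our polarized manifolds. Its data are stable, because $(g-1)/q$ is unchanged.

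Let $\tilde\cX$ be the normalization of $\cX$ in the function field of $\tilde X\times\C$, polarized by the pull-back of $\cL$. This is a test configuration on which $\iota$ acts. The rational map $\cX\dashrightarrow C$ is defined in codimension one, so $\tilde\cX\to\cX$ is \'etale in codimension one. By \eqref{e:intersection}, $\tilde\cX$ has the same $F_0$ as $\cX$, and its Donaldson--Futaki invariant is zero. All of the above therefore applies to it.

The function $\lambda$ of $\tilde\cX$ extends that of $\cX$, by normality. Hence $\tilde\eta\ge\eta$, by \eqref{e:upper} and (S3), and \eqref{e:F0} gives $\tilde\eta=\eta$. So sharp sections remain sharp, and the valuation $(\lambda,-\hat\ell)$ of $\tilde X$ extends that of $X$.

The involution preserves $\lambda$ and $\ell$, and hence this valuation. If its restriction to $\C(\tilde C)$ were non-trivial, its centre would be a point of $\tilde C$ fixed by $\iota$. There is no such point.
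\end{proof}

\subsection{The generic fibre}
Let $W_k=\bigoplus_{\mu\in\Delta_k}\K\chi^\mu$ be the generic fibre of $\cR_k$.

\begin{lemma}\label{l:generic}
For every $\mu\in\Delta_k$, we have $\max\{\lambda(f):f\in W_k,\ \ell(f)=\mu\}=\eta_k(\mu)$.
\end{lemma}

\begin{proof}
Consider the graded ring of $\bigoplus W_k$ for the valuation $(\lambda,-\hat\ell)$. By Lemma~\ref{l:horizontal} and \eqref{e:hat}, it is a $\K$-algebra without zero divisors, whose pieces $U_{k,\mu}$ are indexed by $k$ and $\mu=\hat\ell\in\Z^N$. We know that
$$\sum_\mu\dim_\K U_{k,\mu}=\#\Delta_k,\qquad U_{k,\mu}\ne0\ \text{ for most }\mu\in\Delta_k.$$
If $\dim U_{k,\mu}\ge2$, then $\dim U_{k+l,\mu+\mu'}\ge2$ for most $\mu'\in\Delta_l$. This exceeds the total dimension for large $l$.

Suppose that $U_{k,\mu}\ne0$ with $\mu\notin k\Delta$. Let $j\to\infty$, with $l/j$ tending to a small positive number. Then $j\mu+\Delta_l$ is disjoint from $\Delta_{jk+l}$, and most points of both sets carry non-zero pieces in degree $jk+l$. This again exceeds the total dimension.

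So $U_{k,\mu}$ has dimension one for $\mu\in\Delta_k$ and is zero otherwise. By \eqref{e:hat}, the total $\lambda$-weight of $W_k$ is $\sum_{\mu\in\Delta_k}\eta_k(\mu)$.

Now write the maximum in the statement as $\eta_k(\mu)-\theta(k,\mu)$. Elements attaining these maxima form a basis of $W_k$ adapted to $\lambda$. Hence
\begin{equation}\label{e:zero}
\sum_{\mu\in\Delta_k}\theta(k,\mu)=0.
\end{equation}
The function $\theta$ is integer valued and subadditive. It is bounded above by a multiple of $k$, as one sees by taking $f=\chi^\mu$. It is $\le0$ for most $\mu$, by (S3).

If $\theta(k,\mu)<0$, then $\theta(2jk,j\mu+\mu')\le-j$ for most $\mu'\in\Delta_{jk}$. In degree $2jk$, the negative terms of \eqref{e:zero} then have total size at least a positive multiple of $j^{N+1}$, while the positive terms add up to $o(j^{N+1})$. This is impossible. So $\theta\ge0$, and \eqref{e:zero} gives $\theta=0$.
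\end{proof}

The case $\mu=0$ shows that the section $1\in W_k$ has $\lambda=\eta_k(0)$. Every polynomial lies in some $W_k$. Regarding polynomials as functions on $X$, we deduce that
\begin{equation}\label{e:poly}
v(f)\le\xi\cdot\ell(f)\qquad\text{for all }0\ne f\in\K[z,y],
\end{equation}
with equality for the polynomials representing sharp sections.

Let $\zeta$ be one of the $N$ variables, and $\xi_\zeta$ its weight. By Lemma~\ref{l:generic}, there is a polynomial $\phi_\zeta$ over $\K$ in the smaller variables such that $\zeta^\dagger=\zeta+\phi_\zeta$ has $v(\zeta^\dagger)=\xi_\zeta$. For any such choice, \emph{$v$ is monomial of weight $\xi$ in the variables $\zeta^\dagger$}. Indeed, a non-zero combination of monomials of weight $\lambda$ in these variables has $v\ge\lambda$, and \eqref{e:poly} gives $v\le\lambda$.

\subsection{Regularity of the coordinates}
Fix $p\in C$ and a chart at $p$. It remains to achieve $v(\zeta)=\xi_\zeta$ for all $\zeta$ by elementary changes.

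Let $\zeta$ be the smallest variable for which this fails. For the smaller variables we take $\phi=0$. We delete from $\phi_\zeta$ all monomials of weight $\ge\xi_\zeta$; by \eqref{e:poly}, this does not change $v(\zeta^\dagger)$. Then $\phi_\zeta\ne0$. Let $h_0\chi^\kappa$ be the leading term of its part of lowest weight, so that $\xi\cdot\kappa<\xi_\zeta$. We claim that
\begin{equation}\label{e:change}
\zeta\mapsto\zeta+h_0\chi^\kappa
\end{equation}
is an elementary change. It removes one term from $\phi_\zeta$, so the claim completes the proof by induction.

Let $s\in R_k$ be sharp, with leading term $h\chi^\mu$. Write $\chi^\mu=\chi^{\mu_+}\zeta^d\chi^{\mu_-}$, where $\mu_+$ involves the larger variables and $\mu_-$ the smaller ones. View $s$ as a polynomial in the larger variables, and let $f$ be its leading coefficient, that of $\chi^{\mu_+}$. This coefficient is unchanged when the larger variables are replaced by their daggered versions. As $v$ is monomial in those, we get $v(f)\ge d\,\xi_\zeta+\xi\cdot\mu_-$. Write
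$$f=\sum_{i=0}^df_i\,(\zeta+\phi_\zeta)^i,$$
where the $f_i$ are polynomials in the smaller variables. Every monomial of $f_i$ has weight at least $(d-i)\xi_\zeta+\xi\cdot\mu_-$, and $f_d$ has leading term $h\chi^{\mu_-}$.

Expand $f$ in the undaggered variables. Since $\xi\cdot\kappa<\xi_\zeta$, its part of lowest weight is that of $f_d\phi_\zeta^d$. The leading term of this part is $hh_0^d\chi^{\mu_-+d\kappa}$. But $s$ lies in $\cR_{k,p}$, so
\begin{equation}\label{e:two}
hh_0^d\in\cO_{C,p},\qquad\mu_++\mu_-+d\kappa\in k\Delta .
\end{equation}
By (S3), we can choose $s$ with $\ord_ph<d$. Hence $h_0\in\cO_{C,p}$.

Let $\mu_\zeta$ denote the coordinate of $\mu$ belonging to $\zeta$, and let ${\bf 1}_\zeta$ be the corresponding basis vector. By (S3) and \eqref{e:two}, the map $\mu\mapsto\mu+\mu_\zeta(\kappa-{\bf 1}_\zeta)$ sends $\Delta$ into itself.
\begin{itemize}
\item If $\zeta=y_j$, apply it to the vertex with $\alpha=0$ and all $\beta_{j'}=c+4$. This gives $\kappa=0$.
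\item If $\zeta=z_i$, apply it to the vertex with $\alpha_i=1$ and all $\beta_j=c$. For $\kappa=(\alpha',\beta')$ this gives $x(\kappa)\le1$ and $\beta'_j\le4(1-x(\kappa))$. So $\chi^\kappa$ is either a variable $z_{i'}$ with $i'>i$ or a monomial of $\Pi$.
\end{itemize}
In both cases \eqref{e:change} is elementary. This proves Proposition~\ref{p:rigidity}. \qed

\section{Proof of Proposition~\ref{p:stable}}\label{a:stable}

\subsection{Reduction to one variable}
Put
$$b=1+\frac c4,\qquad\pi(x)=x^r(b-x)^m,\qquad\varsigma=r(r-1)-\frac{2g-2}{q}.$$
Parametrize $\Delta$ by $\mu=(x\theta,\,4(b-x)\tau)$, where $\theta$ lies in the standard $(r-1)$-simplex and $\tau\in[0,1]^m$. Let $f$ be continuous and convex, and let $\bar f(x)$ be its mean over $(\theta,\tau)$. The parametrization is affine in $x$, so $\bar f$ is convex.

For a convex function on a simplex, the mean over the boundary, with equal weights on the facets, is at least the mean over the simplex. Equality holds only for affine functions. To see this, subtract a supporting affine function at the barycentre and integrate along the rays from that point. We apply this inequality to $\theta$ and to each $\tau_j$.

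Relative to the image of $d\mu$ on the $x$-axis, the facets $\alpha_i=0$ have total density $r(r-1)/x$. The $2m$ facets bounding the $\beta_j$ have total density $m/(2(b-x))$. With $C_0=4^mq/(r-1)!$, we obtain
\begin{equation}\label{e:onevariable}
C_0^{-1}\Lambda(f)\ge\pi(1)\bar f(1)+\int_0^1\bar f\,\Phi''\,dx,
\end{equation}
where $\Phi$ is the polynomial defined by
\begin{equation}\label{e:ode}
\Phi''=\pi(x)\Big(\frac\varsigma x+\frac m{2(b-x)}-{\bf s}\Big),\qquad\Phi(0)=\Phi'(0)=0.
\end{equation}
Equality holds in \eqref{e:onevariable} exactly when $f$ is affine in $\theta$ and in each $\tau_j$ separately.

\begin{lemma}
Suppose that $\varsigma>0$ and that, for some constant ${\bf s}$, the solution of \eqref{e:ode} satisfies
\begin{equation}\label{e:boundary}
\Phi(1)=0,\qquad\Phi'(1)=-\pi(1).
\end{equation}
Then the data are stable.
\end{lemma}

\begin{proof}
The second condition says that $\Lambda(1)=0$, so ${\bf s}$ is the constant of Section~\ref{s:bundles}. We show that $\Phi>0$ on $(0,1)$ by counting roots, as in \cite{Hw} and \cite[\S5.3]{AAS}. The function $\Phi$ is positive near both ends of $(0,1)$. If it were $\le0$ somewhere in between, then $\Phi'$ would have three zeros in $(0,1)$. As $\Phi'(0)=0$, so would $\Phi''$. But $\Phi''$ is the product of $x^{r-1}(b-x)^{m-1}$ and a non-zero polynomial of degree at most $2$.

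Integrating by parts, the right side of \eqref{e:onevariable} is the integral of $\Phi$ against the positive measure $\bar f''$ on $(0,1)$. Hence $\Lambda(f)\ge0$, with equality for affine $f$.

If $\Lambda(f)=0$, then $\bar f$ is affine, and so $f$ is affine in each of $x$, $\theta$ and $\tau_j$ separately. Through every interior point of $\Delta$ there are then $N$ segments, in independent directions, on which $f$ is affine. A supporting affine function at this point agrees with $f$ on these segments, and hence on their convex hull. So $f$ is locally affine, and therefore affine.
\end{proof}

\subsection{The choice of weights}
For the data $(2,1,\frac15,1,q)$ we have $b=\frac{21}{20}$ and $\varsigma=2$. Take
$${\bf s}=6,\qquad\Phi(x)=\tfrac1{20}\,x^3(1-x)(7-6x).$$
Both sides of \eqref{e:ode} are equal to $\frac{21}{10}x-\frac{39}5x^2+6x^3$, and $\Phi'(1)=-\frac1{20}=-\pi(1)$. These data are therefore stable.

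For general $r$ and $m$, we regard \eqref{e:boundary} as two linear equations for the weights $(\varsigma,{\bf s})$. Their coefficients lie in $\Q[b]$. Up to sign, their determinant is
$$\int_0^1\frac\pi x\,dx\int_0^1x\pi\,dx-\Big(\int_0^1\pi\,dx\Big)^2,$$
which is positive for $b\ge1$ by the Cauchy--Schwarz inequality. The solution $\varsigma(b)$ is thus continuous on $[1,\infty)$ and rational at rational points. At $b=1$ the equations are solved by
$$\Phi(x)=\frac{x^{r+1}(1-x)^{m+1}}{2(m+1)},\qquad\varsigma(1)=\frac{r(r+1)}{2(m+1)}.$$
Since $r\ge2$ and $m\ge1$, we have $0<\varsigma(1)<r(r-1)$.

Choose a rational $b>1$ for which $0<\varsigma(b)<r(r-1)$ still holds. Put $c=4(b-1)$, and choose integers $g\ge2$ and $q$ with
$$\frac{2g-2}q=r(r-1)-\varsigma(b).$$
The resulting data are stable, and $q$ can be taken arbitrarily large. \qed

\begin{thebibliography}{99}

\bibitem{ACC} H. Abban, P. Cascini and I. Cheltsov, \emph{A Matsushima theorem for K-polystable polarised smooth Fano threefolds}, arXiv:2604.20440.

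\bibitem{ABHX} J. Alper, H. Blum, D. Halpern-Leistner and C. Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}, Invent. Math. 222 (2020).

\bibitem{AAS} V. Apostolov, H. Auvray and L. M. Sektnan, \emph{Extremal K\"ahler Poincar\'e type metrics on toric varieties}, arXiv:1711.08424.

\bibitem{ACGT} V. Apostolov, D. M. J. Calderbank, P. Gauduchon and C. W. T{\o}nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry III: extremal metrics and stability}, Invent. Math. 173 (2008).

\bibitem{BX} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).

\bibitem{BC} S. Boucksom and H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

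\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, preprint, 2025.

\bibitem{CD} G. Codogni and R. Dervan, \emph{Non-reductive automorphism groups, the Loewy filtration and K-stability}, Ann. Inst. Fourier 66 (2016).

\bibitem{CS} G. Codogni and J. Stoppa, \emph{Torus equivariant K-stability}, in: Moduli of K-stable varieties, Springer INdAM Ser. 31, 2019.

\bibitem{DZ} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint, 2025.

\bibitem{DN} R. Dervan and P. Naumann, \emph{Moduli of polarised manifolds via canonical K\"ahler metrics}, arXiv:1810.02576.

\bibitem{Do} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).

\bibitem{FS} A. Fujiki and G. Schumacher, \emph{The moduli space of extremal compact K\"ahler manifolds and generalized Weil--Petersson metrics}, Publ. Res. Inst. Math. Sci. 26 (1990).

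\bibitem{Har} R. Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. 43 (1971).

\bibitem{Hat} M. Hattori, \emph{On positivity of CM line bundles on the moduli space of klt good minimal models with $\kappa=1$}, arXiv:2601.18208.

\bibitem{Hw} A. D. Hwang, \emph{On existence of K\"ahler metrics with constant scalar curvature}, Osaka J. Math. 31 (1994).

\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{LWX} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).

\bibitem{Lic} A. Lichnerowicz, \emph{Sur les transformations analytiques des vari\'et\'es k\"ahl\'eriennes compactes}, C. R. Acad. Sci. Paris 244 (1957).

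\bibitem{Liu} J. Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, arXiv:2608.19301.

\bibitem{Ma} Y. Matsushima, \emph{Sur la structure du groupe d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e kaehl\'erienne}, Nagoya Math. J. 11 (1957).

\bibitem{Mu} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem{Od} Y. Odaka, \emph{On the GIT stability of polarized varieties: a survey}, Proceedings of the Kinosaki algebraic geometry symposium, 2010.

\bibitem{Ro} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Filtrations and test-configurations}, with an appendix by S. Boucksom, Math. Ann. 362 (2015).

\bibitem{Ti} G. Tian, \emph{K\"ahler--Einstein metrics with positive scalar curvature}, Invent. Math. 130 (1997).

\bibitem{TZ} G. Tian and K. Zhang, \emph{On the geometry of K-semistable manifolds}, arXiv:2612.01921.

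\bibitem{Tr} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.

\bibitem{WN} D. Witt Nystr\"om, \emph{Test configurations and Okounkov bodies}, Compos. Math. 148 (2012).

\bibitem{Za} O. Zariski, \emph{The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface}, Ann. of Math. 76 (1962).

\end{thebibliography}

\end{document}
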